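\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\usepackage[hidelinks]{hyperref}
\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{coro}[theo]{Corollary}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{rema}[theo]{Remark}
\newtheorem{defi}[theo]{Definition}
\newtheorem*{ques}{Question}
\numberwithin{equation}{section}
\newcommand{\bR}{\mathbb R}
\newcommand{\bZ}{\mathbb Z}
\newcommand{\bT}{\mathbb T}
\newcommand{\bQ}{\mathbb Q}
\newcommand{\ii}{{\rm i}}
\newcommand{\se}{\mathsf e}
\newcommand{\sr}{\mathsf r}
\newcommand{\spu}{\mathsf p}
\newcommand{\cL}{\mathcal L}

\begin{document}

\title[Energy Cascade for NLS With Quasi-Periodic Initial Data]{Energy Cascade and Large Time Dynamics of Nonlinear Schr\"odinger Equations With Quasi-Periodic Initial Data}
\author{Claude}
\date{Autonomous unpublished manuscript}

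\begin{abstract}
We study the large time behavior of the one-dimensional Schr\"odinger equation with nonlinearity $\pm|u|^{2p}u$, $p\geq2$, and quasi-periodic initial data. For every frequency vector, including the periodic case, and every $s>3$, we construct solutions whose $H^s$ norm grows from $\delta$ to $1/\delta$ in a time polynomial in $1/\delta$. For the defocusing equation and a residual set of frequency vectors, we construct a global solution with small smooth initial data, quasi-periodic in space in the sense of Besicovitch, whose high Sobolev norms tend to infinity at least like a power of $t$.

The proof uses a large family of modes of nearly constant amplitude to drive a weak signal along a chain of six-wave resonances. A graph argument and the square sieve realize this chain in integers of polynomial size and exclude the resonances that would make it unstable.
\end{abstract}

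\maketitle
\tableofcontents

\section{Introduction}

We consider initial data on the real line of the form
\begin{equation}\label{id}
u(0,x)=V(x)=\sum_{n\in\bZ^\nu}c(n)e^{\ii\langle n\rangle x},\qquad\langle n\rangle=n\cdot\omega .
\end{equation}
The frequency vector $\omega\in\bR^\nu$ is non-resonant, meaning that $\langle n\rangle\neq0$ for $n\neq0$. We allow $\nu=1$, the periodic case. The equation is
\begin{equation}\label{nls}
\tag{cNLS}\ii\partial_tu+\partial_x^2u+\lambda|u|^{2p}u=0,\qquad p\in\mathbb N,
\end{equation}
with $\lambda=1$ (focusing) or $\lambda=-1$ (defocusing). For a solution $u(t,x)=\sum_nc(t,n)e^{\ii\langle n\rangle x}$, the Sobolev norm per unit length is
\begin{equation}\label{norm}
\|u(t)\|_s^2=\sum_{n\in\bZ^\nu}(1+|\langle n\rangle|)^{2s}|c(t,n)|^2 .
\end{equation}
In the defocusing case, the mean mass and energy control this norm for $s\leq1$. We ask whether it stays bounded for larger $s$, or whether energy can move to arbitrarily high frequencies. Three lines of work lead to this question.

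The first is the Cauchy theory for \eqref{id}. Damanik, Li and Xu \cite{DLX} proved local existence and uniqueness for every $p$ when $c(n)$ has power-law decay. They also showed that, with a nonlinearity of size $\epsilon$, the solution follows the linear flow up to time $\epsilon^{-1+\eta}$. Other local results are in \cite{Oh,DSS,S}. For $p=1$, global existence for large smooth data was recently established by Klaus \cite{K26} in the defocusing case and by Kotani, Wang, Xu and Zhang \cite{KWXZ} for both signs. The problem posed in \cite{K23}, which motivated \cite{DLX}, also asks for the large time behavior.

The second is Deift's conjecture \cite{D} that almost periodic KdV data evolve almost periodically in time. For small analytic data with Diophantine frequencies, Damanik and Goldstein \cite{DG} proved that the Fourier coefficients decay uniformly in time, and almost periodicity was proved in \cite{BDGL}. Fillman, Li, Luki\'c and Zhou \cite{FLLZ} obtained almost periodicity for the defocusing cubic NLS with such data. Counterexamples for other classes of data are given in \cite{CKV,F}. All these results concern integrable equations. The paper \cite{DLX} was prompted by a question of Kappeler about higher powers, where integrability is not available.

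The third is the following problem from the theory of weak turbulence.

\begin{ques}[Bourgain \cite{B00}]
Does the defocusing NLS on a torus have a smooth global solution with an unbounded Sobolev norm?
\end{ques}

Kuksin \cite{Ku} proved growth for large data. For the cubic equation on $\bT^2$, Colliander, Keel, Staffilani, Takaoka and Tao \cite{CKSTT} constructed solutions whose $H^s$ norm, $s>1$, starts arbitrarily small and becomes arbitrarily large. Higher powers on $\bT^2$ were treated in \cite{HP15,GHP}. Guardia and Kaloshin \cite{GK} obtained growth by a large factor in polynomial time, and an exponential time bound when the initial $H^s$ norm is required to be small. Unbounded orbits exist for modified nonlinearities \cite{H}, and on $\bR\times\bT^d$, $2\le d\le4$, with a sub-polynomial lower bound along a sequence of times \cite{HPTV}. In one dimension the cubic equation has no such growth on the circle, because of its conservation laws. For the quintic equation on the circle, Gr\'ebert and Thomann \cite{GT} and Haus and Procesi \cite{HP17} found recurrent exchanges of energy among a few modes. To our knowledge, growth from small to large norm was not known in one dimension for any power.

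\medskip
{\bf Hypothesis.}\quad Throughout, $p\geq2$ is an integer.

\medskip
{\bf Main Results.}\quad Theorem \ref{main1} gives a one-dimensional version of the theorem of \cite{CKSTT}. It holds for both signs, every $\omega$ and every $s>3$, and the time is polynomial even though the initial norm is small. It also shows that a power-law bound on $c(n)$ does not persist uniformly in time, however small the data, and that the linear approximation of \cite{DLX} breaks down at times of order $\epsilon^{-1}$. Theorem \ref{main2} gives a single smooth global solution of the defocusing equation with
\[
\|u(t)\|_s\geq t^{\sigma s}\qquad\text{for every large $s$ and all sufficiently large $t$}.
\]
Thus the analogue of Bourgain's question for Besicovitch quasi-periodic solutions on the line has a positive answer, with a polynomial rate.

\begin{rema}
(a) The solution in Theorem \ref{main2} is quasi-periodic in the mean square sense. We do not obtain an unbounded orbit among periodic or Bohr almost periodic functions; see Remark \ref{limits}.

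(b) The reduction to a resonant system on a generic finite set of modes follows \cite{CKSTT}; see also \cite{PP}. Our set and the dynamics on it are different, and no heteroclinic orbits are used. Most modes act as a time-dependent potential for the others, as in the linear examples of Bourgain \cite{B99}. Positive commutators were used to prove growth for linear equations by Maspero \cite{M}. Theorem \ref{main2} uses rational approximation of the frequency in the manner of Anosov and Katok \cite{AK}.
\end{rema}

{\bf Outline of Proof.}\quad The steps are as follows.
\[
\begin{array}{ccccc}
\boxed{\text{Ladder graph}}&\xrightarrow{\text{square sieve}}&\boxed{\text{Resonant set}}&\xrightarrow{\text{averaging}}&\boxed{\text{Finite system}}\\[1mm]
&&&&\big\downarrow\\[1mm]
\boxed{\text{Infinite growth}}&\xleftarrow{\text{rational }\omega}&\boxed{\text{Finite growth}}&\xleftarrow{\text{scaling}}&\boxed{\text{Ballistic transport}}
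\end{array}
\]

\section{Preliminaries}

We recall the two notions of quasi-periodicity in Subsection \ref{sqp}. We then introduce the graph that encodes our resonances in Subsection \ref{sgraph}, and its labelings in Subsection \ref{slab}.

\subsection{Spatially Quasi-Periodic Functions}\label{sqp}

By a trigonometric polynomial we mean a finite sum \eqref{id}.

\begin{defi}
A bounded function on $\bR$ is quasi-periodic with frequency vector $\omega$ in the sense of {\bf Bohr} if it is a uniform limit of trigonometric polynomials. It is quasi-periodic in the sense of {\bf Besicovitch} if it is a limit of trigonometric polynomials in the seminorm
\[
\limsup_{L\to\infty}\Big(\frac1{2L}\int_{-L}^L|f(x)|^2\,dx\Big)^{1/2}.
\]
\end{defi}

In both cases the coefficients $c(n)$ are defined by mean values, and Parseval's identity holds.

Let $\bT=\bR/2\pi\bZ$, give $\bT^\nu$ its normalized Haar measure, and put $\partial_\omega=\omega\cdot\nabla_\theta$. If $U(t,\theta)$ is a smooth solution of
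\begin{equation}\label{hull}
\ii\partial_tU+\partial_\omega^2U+\lambda|U|^{2p}U=0,\qquad\theta\in\bT^\nu,
\end{equation}
then $U(t,\theta+x\omega)$ solves \eqref{nls} for each $\theta$. Equation \eqref{hull} makes sense for all $\omega\in\bR^\nu$, resonant or not. We denote its flow by $S^\omega(t)$; see Lemma \ref{local}.

\subsection{Combinatorial Structure: The Ladder Graph}\label{sgraph}

\begin{defi}
The {\bf ladder graph} of length $J$ has the vertices $*,1,\dots,J$, where $0$ and $J+1$ both stand for $*$. Its set $E$ of directed edges consists of
\begin{itemize}
\item the {\bf rungs} $\sr_j$ from $j$ to $j+1$, for $0\leq j\leq J$;
\item the {\bf pumps} $\spu_{j,1},\spu_{j,2}$ from $*$ to $j$ and $\spu_{j,3},\spu_{j,4}$ from $j$ to $*$, for $1\leq j\leq J$.
\end{itemize}
For $1\leq j\leq J$, let $\rho_j\in\bZ^E$ equal $1$ on the three edges entering $j$, $-1$ on the three edges leaving $j$, and $0$ elsewhere. The {\bf resonance lattice} $\cL$ is the integer span of $\rho_1,\dots,\rho_J$.
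\end{defi}

Each edge will be a Fourier mode, and each vertex $j$ a six-wave resonance. Write $|\ell|=\sum_{\se}|\ell(\se)|$, and let $\cL'$ be the set of $\ell\in\cL$ with $|\ell|\leq2p+2$, other than $0$ and the vectors $\pm\rho_j$.

\begin{prop}\label{count}
Every nonzero $\ell\in\cL$ satisfies $|\ell|\geq6$ and $\sum_j|\ell(\sr_j)|\geq2$. Moreover,
\begin{equation}\label{sumL}
\sum_{\ell\in\cL'}J^{p+1-|\ell|/2}\leq C_pJ^{p-3}.
\end{equation}
\end{prop}

\begin{proof}
Let $\ell=\sum d_j\rho_j$ and $d_0=d_{J+1}=0$. Then $\ell(\spu_{j,i})=\pm d_j$ and $\ell(\sr_j)=d_{j+1}-d_j$. Suppose that the support of $d$ consists of $r\geq1$ maximal intervals. Then the rungs contribute at least $2r$ to $|\ell|$, and $|\ell|\geq4\sum|d_j|+2r\geq6r$. For $\ell\in\cL'$ we have $\sum|d_j|\geq2$, so $|\ell|\geq10$. There are $O_p(J^r)$ elements of $\cL'$ with a given $r\le p$, and $r+p+1-\max(5,3r)\leq p-3$.
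\end{proof}

\begin{prop}\label{cycle}
Let $\ell\in\bZ^E$. Either $\ell+\cL$ contains a vector with nonnegative entries, or the sum of $\ell$ over some simple directed cycle is negative.
\end{prop}

\begin{proof}
This is the usual shortest path argument. Regard $\ell(\se)$ as the length of $\se$ and suppose that no cycle has negative length. Then the least length $d_j$ of a directed path from $*$ to $j$ is a well-defined integer, and $d_*=0$. On an edge $\se$ from $i$ to $i'$, the vector $\ell-\sum d_j\rho_j$ takes the value $\ell(\se)+d_i-d_{i'}\geq0$.
\end{proof}

\subsection{Admissible Labelings}\label{slab}

For a labeling $k:E\to\bR$ and $\ell\in\bZ^E$, put
\[
\sigma_i(\ell)=\sum_{\se\in E}\ell(\se)k(\se)^i\quad(i=0,1,2),\qquad Q_\ell(k)=\sigma_0(\ell)\sigma_2(\ell)-\sigma_1(\ell)^2 .
\]
Let $\mathsf S(x,y,z)=(y-z,z-x,x-y)$. This matrix is skew-symmetric and annihilates $(1,1,1)$.

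\begin{defi}
A labeling $k$ is {\bf admissible} if for each $1\le j\le J$ there are $W_j\in\bR^3$ and $q_j\in\bR\setminus\{0\}$ with
\begin{equation}\label{adm}
\begin{aligned}
\big(k(\sr_{j-1}),k(\spu_{j,1}),k(\spu_{j,2})\big)&=W_j+q_j\mathsf SW_j,\\
\big(k(\sr_j),k(\spu_{j,3}),k(\spu_{j,4})\big)&=W_j-q_j\mathsf SW_j .
\end{aligned}
\end{equation}
\end{defi}

The two triples in \eqref{adm} have the same sum and the same sum of squares. Hence, for an admissible labeling,
\begin{equation}\label{resL}
\sigma_0=\sigma_1=\sigma_2=0\quad\text{on }\cL .
\end{equation}

\begin{prop}\label{neg}
Suppose that $\sigma_0(\ell)\geq0$ and that $\ell+\cL$ contains no nonnegative vector. Then $Q_\ell(k)<0$ for some admissible labeling $k$.
\end{prop}

\begin{proof}
By Proposition \ref{cycle}, $\ell$ has a sum $w<0$ over some simple cycle. Let $k_0$ be the indicator function of this cycle. Then $Q_\ell(k_0)=w(\sigma_0(\ell)-w)<0$. It suffices to show that $k_0$ is a limit of admissible labelings.

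Condition \eqref{adm} says that the outgoing triple at $j$ is the image of the incoming triple under
\[
\mathsf O(q_j)=(1-q_j\mathsf S)(1+q_j\mathsf S)^{-1}.
\]
The matrices $\mathsf O(0)$, $\mathsf O(1)$, $\mathsf O(-1)$ are the three cyclic permutations of the coordinates. For $k_0$, the two triples at $j$ are both zero or both standard basis vectors. So they are related by $\mathsf O(q_j)$ with $q_j\in\{0,\pm1\}$. Keep the labels of the edges leaving $*$, replace each $q_j=0$ by a small $q\neq0$, and recompute the outgoing triples in the order $j=1,\dots,J$. The resulting labeling is admissible and tends to $k_0$ as $q\to0$.
\end{proof}

\subsection{Notations}

The letter $N$ denotes a large integer, and
\[
J=N^2,\qquad\beta=J^{-1},\qquad P=2p+1.
\]
Until the end of Subsection \ref{sclimb}, the constants $C,C_0,c_0,c_1$ and those implied by $\lesssim$ and $O(\cdot)$ depend only on $p$. For sequences on $\bZ$ we write $\|a\|_{h^1}^2=\sum(1+k^2)|a_k|^2$. The space $h^1$ is an algebra under convolution, and $\|a\|_{\ell^1}\lesssim\|a\|_{\ell^2}^{1/2}\|a\|_{h^1}^{1/2}$.

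\section{Energy Cascade for cNLS}

We now state the two main results.

\begin{theo}[Finite cascade]\label{main1}
Let $p\geq2$, $\lambda=\pm1$, $\nu\geq1$, and let $\omega\in\bR^\nu$ be non-resonant. There are $s_0>3$ and $\vartheta\in(0,1)$, depending only on $p$, such that the following holds for every $0<\delta<1/2$. In each item there is a trigonometric polynomial $V$, generating a global solution $u$, and a number $T>0$ with the stated properties.
\begin{enumerate}
\item (Growth in polynomial time) Given $s>3$,
\[
\|V\|_s\leq\delta,\qquad\|u(T)\|_s\geq\delta^{-1},\qquad T\leq\delta^{-C(p,s,\omega)}.
\]
\item (Loss of decay) Given $\mathtt r\geq s_0$,
\[
|c(n)|\leq\delta(1+|n|)^{-\mathtt r}\ \text{ for all }n,\qquad\sup_n(1+|n|)^{\vartheta\mathtt r}|c(T,n)|\geq\delta^{-1}.
\]
\item (Band-limited data) Given $s\geq s_0$, and if $\nu\geq2$,
\[
c(n)=0\ \text{ for }|\langle n\rangle|>1,\qquad\sum_n|c(n)|\leq\delta,\qquad\|u(T)\|_s\geq\delta^{-1}.
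\]
\item (Weak nonlinearity) Given $s>3$, replace $\lambda$ by $\lambda\epsilon$ in \eqref{nls}. Then $\|u(T/\epsilon)\|_s\geq\delta^{-1}\|V\|_s>0$ for all sufficiently small $\epsilon>0$, with $V$ and $T$ independent of $\epsilon$.
\end{enumerate}
\end{theo}

\begin{theo}[Infinite cascade]\label{main2}
Let $p\geq2$, $\lambda=-1$ and $\nu\geq2$. There are $\sigma,s_1>0$, depending only on $p$, and a residual set of non-resonant $\omega\in\bR^\nu$, such that for each such $\omega$ and each $\delta>0$ there is a solution $u\in C^\infty(\bR^2)$ of \eqref{nls} with the following properties.
\begin{enumerate}
\item (Small data) $\sup_x|\partial_x^ku(0,x)|\leq\delta$ for $0\leq k\leq1/\delta$.
\item (Regularity and uniqueness) Every derivative of $u$ is bounded on every strip $[-T,T]\times\bR$. No other solution with this property has the same initial data.
\item (Quasi-periodicity) For all $t$ and $k$, the function $\partial_x^ku(t,\cdot)$ is Besicovitch quasi-periodic with frequency vector $\omega$. In particular, all the norms $\|u(t)\|_s$ are finite.
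\item (Asymptotic dynamics) For every $s\geq s_1$, we have $\|u(t)\|_s\geq t^{\sigma s}$ for all sufficiently large $t$.
\end{enumerate}
\end{theo}

Both theorems follow from a quantitative statement about the periodic problem
\begin{equation}\label{per}
\ii\partial_tw+\partial_x^2w+\lambda\epsilon|w|^{2p}w=0,\qquad x\in\bT .
\end{equation}

\begin{prop}\label{core}
There are $c_0>0$ and an integer $K\geq3$, depending only on $p$, with the following property. For $\lambda=\pm1$ and every large $N$, there are $R\in[1,N^K]$, $\tau_N\in[N^{-K},N^2]$ and a function $G_N$ on $\bT$ such that
\begin{equation}\label{G}
\widehat G_N(k)=0\ \text{ for }|k|>R,\qquad|\widehat G_N(k)|\leq1,\qquad\sum_k|\widehat G_N(k)|\leq5N^2 .
\end{equation}
For every $0<\epsilon\leq N^{-K}$, the solution of \eqref{per} with $w(0)=G_N$ is global, and
\begin{equation}\label{high}
\sum_{|k|\geq c_0NR}|\widehat w(t,k)|^2\geq c_0N^{-4}\qquad\text{whenever }\tau_N/2\leq\epsilon t\leq\tau_N .
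\end{equation}
\end{prop}

Subsections \ref{sset}--\ref{sclimb} prove Proposition \ref{core}. The two theorems are deduced in Subsections \ref{sfinite} and \ref{sinfinite}.

\subsection{The Resonant Set}\label{sset}

In this subsection we label the ladder graph by integers. The pumps receive labels of size at most $R$, while the rungs climb to size $NR$.

\begin{lemm}\label{set}
Let $N$ be large, $B=N^{16p+20}$ and $R=C_0NB^2$, with $C_0$ a suitable constant. There is an injective admissible labeling $k:E\to\bZ$, with image $\Sigma$, such that:
\begin{itemize}
\item[(i)] $|k(\se)|\leq R$ for all pumps and for $\sr_0,\sr_1$, and $k(\sr_j)\geq2jR/(C_0N)$ for all $j$.
\item[(ii)] Suppose that $\ell\in\bZ^E$, $|\ell|\leq2p+2$, $m\in\{0,1,2\}$, and that integers $z_1,\dots,z_m$ satisfy
\begin{equation}\label{moments}
\sigma_0(\ell)=m,\qquad\sigma_1(\ell)=\sum_{i=1}^m z_i,\qquad\sigma_2(\ell)=\sum_{i=1}^m z_i^2 .
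\end{equation}
Then $z_1,\dots,z_m\in\Sigma$. If $m=0$, then $\ell\in\cL$.
\end{itemize}
\end{lemm}

\begin{proof}
Introduce variables $e_0,\dots,e_J$, $f_1,\dots,f_J$, $g_1,\dots,g_J$. Put $\Delta_j=e_j-e_{j-1}$, $q_j=B/g_j$, and
\[
W_j^1=B(e_{j-1}+e_j),\qquad W_j^2=W_j^1-g_jf_j,\qquad W_j^3=W_j^2+g_j\Delta_j .
\]
Then
\[
q_j\mathsf SW_j=B\,(-\Delta_j,\ \Delta_j-f_j,\ f_j).
\]
So \eqref{adm} consistently defines a labeling, with $k(\sr_j)=2Be_j$. Each label is an integer polynomial in at most four of the variables. It has degree at most one in each variable and coefficients $O(B)$. Every admissible labeling arises from real values of the variables, namely
\[
e_j=k(\sr_j)/(2B),\qquad g_j=B/q_j,\qquad f_j=(W_j^1-W_j^2)/g_j .
\]

Choose the variables independently and uniformly among the integers with
\[
e_j\in jB+[0,B),\qquad f_j\in2jB/N+[0,B),\qquad g_j\in NB+[0,B).
\]
Since $j\leq N^2$, we have $\Delta_j=O(B)$, $f_j=O(NB)$, $W_j^1=2jB^2+O(B^2)$ and $g_jf_j=2jB^2+O(NB^2)$. Hence $W_j^2$, $W_j^3$ and all pump labels are $O(NB^2)$. This proves (i).

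Call $\ell$ bad if $|\ell|\leq2p+2$, $\sigma_0(\ell)\in\{0,1,2\}$, and $\ell+\cL$ contains no nonnegative vector. For bad $\ell$, the polynomial $Q_\ell$ involves at most $8p+8$ variables and has degree at most two in each. By Proposition \ref{neg}, it is negative at some real point. By Lemma \ref{sieve}, its value is a perfect square with probability $O(B^{-1/4})=O(N^{-4p-5})$. There are $O(N^{4p+4})$ bad vectors. So we can fix the variables so that $Q_\ell(k)$ is not a perfect square for any bad $\ell$.

If \eqref{moments} holds, then $Q_\ell(k)$ equals $0$ for $m\leq1$ and $(z_1-z_2)^2$ for $m=2$. Thus $\ell$ is not bad, and $\ell+\cL$ contains a nonnegative vector $\ell'$. By \eqref{resL}, $\ell'$ also satisfies \eqref{moments}, so it is a sum of $m$ standard basis vectors. If $m=0$, this gives $\ell\in\cL$. If $m=1$ or $2$, it gives $m$ elements of $\Sigma$ with the same sum and sum of squares as the $z_i$. These elements equal the $z_i$ up to order, which proves (ii).

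Finally, two edges with the same label would give an element of $\cL$ with $|\ell|=2$, contrary to Proposition \ref{count}.
\end{proof}

We identify $E$ with $\Sigma$ and define the initial data by
\begin{equation}\label{data}
\widehat G_N=1\text{ on the pumps},\qquad\widehat G_N(\sr_0)=\beta,\qquad\widehat G_N(\sr_1)=\ii\lambda\beta,
\end{equation}
with all other coefficients zero. Then \eqref{G} holds.

\subsection{Infinite-Dimensional ODEs and Averaging}

Put $\Lambda=5NR$. In this subsection and the next, we impose finitely many conditions of the form $\epsilon\leq(N\Lambda)^{-C}$. They all follow from $\epsilon\leq N^{-K}$ if $K$ is large.

The quantity $\|\widehat w\|_{h^1}^2-\frac{\lambda\epsilon}{p+1}\|w\|_{L^{2p+2}}^{2p+2}$ is conserved, and $\|\widehat G_N\|_{h^1}\leq4NR$. Since $\|w\|_{L^\infty}\lesssim\|\widehat w\|_{h^1}$, a continuity argument shows that $w$ is global and
\[
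\|\widehat w(t)\|_{h^1}\leq\Lambda\qquad\text{for all }t .
\]

Let $\tau=\epsilon t$ and $a_k(\tau)=e^{\ii k^2t}\widehat w(t,k)$. With a dot for $d/d\tau$, equation \eqref{per} becomes
\begin{equation}\label{ode}
\dot a_k=\ii\lambda\sum_{k_1-k_2+\dots+k_P=k}e^{\ii\Omega\tau/\epsilon}\,a_{k_1}\overline{a_{k_2}}\cdots a_{k_P},\qquad\Omega=k^2-k_1^2+k_2^2-\dots-k_P^2 .
\end{equation}
Let $\mathcal R(a)_k$ be the part of this sum with $\Omega=0$. Define
\[
v_k=a_k-\lambda\epsilon\sum_{\substack{k_1-k_2+\dots+k_P=k\\\Omega\neq0}}\frac{e^{\ii\Omega\tau/\epsilon}}{\Omega}\,a_{k_1}\overline{a_{k_2}}\cdots a_{k_P}.
\]

\begin{lemm}\label{avg}
With $\eta=C\epsilon\Lambda^{2P}$, we have for all $\tau$
\[
\|v-a\|_{h^1}\leq\eta,\qquad\|\dot v-\ii\lambda\mathcal R(v)\|_{h^1}\leq\eta .
\]
\end{lemm}

\begin{proof}
A nonzero $\Omega$ satisfies $|\Omega|\geq1$. So the algebra property gives $\|v-a\|_{h^1}\lesssim\epsilon\Lambda^P$ and $\|\dot a\|_{h^1}\lesssim\Lambda^P$. In $\dot v$, the terms where the derivative falls on the exponential cancel the terms of \eqref{ode} with $\Omega\neq0$. The terms where it falls on a factor of the product are $O(\epsilon\Lambda^{2P-1})$ in $h^1$. The same bound holds for $\mathcal R(a)-\mathcal R(v)$.
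\end{proof}

\subsection{The Solution Stays Close to the Resonant Set}

Gronwall's inequality would lose an exponential of $N$ at this point. We avoid this by using Lemma \ref{set}(ii) with $m=2$.

Write $v=y+z$, where $y$ is supported on $\Sigma$ and $z$ on its complement. Call $(k_1,\dots,k_{P+1})$ resonant if $\sum(-1)^ik_i=\sum(-1)^ik_i^2=0$, and put
\[
H(y)=\frac1{p+1}\sum_{\text{resonant}}y_{k_1}\overline{y_{k_2}}\cdots y_{k_P}\overline{y_{k_{P+1}}} .
\]

\begin{lemm}\label{finite}
For $0\leq\tau\leq J$,
\begin{equation}\label{fin}
\dot y=\ii\lambda\,\partial_{\bar y}H(y)+\mathcal E,\qquad\|\mathcal E\|_{\ell^2}\leq J^{-4},\qquad\|y-a\|_{\ell^2}\leq J^{-4}.
\end{equation}
\end{lemm}

\begin{proof}
Let $\zeta=\|z\|_{\ell^2}$. By Lemma \ref{avg}, $\zeta(0)\leq\eta$ and
\[
\frac{d}{d\tau}\zeta^2\leq2\Big|\operatorname{Im}\sum_{\text{resonant}}v_{k_1}\overline{v_{k_2}}\cdots v_{k_P}\overline{z_{k_{P+1}}}\Big|+2\eta\zeta .
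\]
Substitute $v=y+z$ and sort the terms by the number of indices outside $\Sigma$.

There is no resonant tuple with exactly one or two indices outside $\Sigma$, all in even positions. Indeed, let $\ell$ count the remaining indices, with sign $+$ in odd positions and $-$ in even positions. Then \eqref{moments} holds with the outside indices as the $z_i$, contrary to Lemma \ref{set}(ii).

Hence the terms with at most two outside indices add up to
\[
(p+1)\sum_{\text{resonant}}z_{k_1}\overline{y_{k_2}}\,y_{k_3}\cdots y_{k_P}\overline{z_{k_{P+1}}} .
\]
Reversing the order of the indices conjugates this sum, so it is real. By Young's inequality, the terms with at least three outside indices are $O(\Lambda^{2p-1}\zeta^2\|z\|_{\ell^1})=O(\Lambda^{2p}\zeta^{5/2})$. Therefore
\[
\frac{d}{d\tau}\zeta^2\leq C\Lambda^{2p}\zeta^{5/2}+2\eta\zeta .
\]

We may assume $C\Lambda^{2p}(3J\eta)^{3/2}\leq\eta$. As long as $\zeta\leq3J\eta$, the right side is then at most $3\eta\zeta$, and so $\zeta\leq\eta(1+3\tau/2)$. By continuity, $\zeta\leq3J\eta$ on $[0,J]$.

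On $\Sigma$ we have $\mathcal R(y)=\partial_{\bar y}H(y)$. Also $\|\mathcal R(v)-\mathcal R(y)\|_{\ell^2}\lesssim\Lambda^{2p}\zeta$. Thus \eqref{fin} follows from Lemma \ref{avg} if $K$ is large.
\end{proof}

\subsection{The Signal Climbs the Ladder}\label{sclimb}

In this subsection we analyze \eqref{fin} on $0\leq\tau\leq J$. The polynomial $H$ has real coefficients. Replacing $y$ by $\bar y$ if necessary, we may therefore take $\lambda=1$ in \eqref{data} and in the differential equation \eqref{fin}.

Put $I_\se=|y_\se|^2$ and $y^{[\ell]}=y^{\ell^+}\bar y^{\ell^-}$, where $\ell^\pm$ are the positive and negative parts of $\ell$. By \eqref{resL} and Lemma \ref{set}(ii) with $m=0$,
\begin{equation}\label{H}
H=\sum_{\substack{\ell\in\cL\\|\ell|\leq2p+2}}h_\ell(I)\,y^{[\ell]},\qquad h_\ell(I)=p!\,(p+1)!\sum_{|\mu|=p+1-|\ell|/2}\frac{I^\mu}{(\mu+\ell^+)!\,(\mu+\ell^-)!},
\end{equation}
where $\mu$ runs over multi-indices on $E$. There are $5J+1$ variables. So if all $I_\se\in[0,2]$, every partial derivative of order $i\leq2$ satisfies
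\begin{equation}\label{hb}
|\partial^ih_\ell(I)|\lesssim J^{p+1-|\ell|/2-i}.
\end{equation}
For any weights $\varphi\in\bR^E$, equations \eqref{fin} and \eqref{H} give
\begin{equation}\label{act}
\frac{d}{d\tau}\sum_\se\varphi_\se I_\se=-\ii\sum_\ell(\varphi\cdot\ell)\,h_\ell(I)\,y^{[\ell]}+2\operatorname{Re}\sum_\se\varphi_\se\overline{y_\se}\,\mathcal E_\se .
\end{equation}
Finally, write
\[
b_j=y_{\sr_j},\qquad A_j=y_{\spu_{j,1}}y_{\spu_{j,2}}\overline{y_{\spu_{j,3}}}\,\overline{y_{\spu_{j,4}}},\qquad A_0=A_{J+1}=0 .
\]
Then $y^{[\rho_j]}=A_jb_{j-1}\overline{b_j}$. We first show that the pump amplitudes are nearly constant.

\begin{lemm}\label{frozen}
We have $\|b\|_{\ell^2}^2\leq3\beta^2$, and $I_\se=1+O(\beta^2)$ for every pump $\se$.
\end{lemm}

\begin{proof}
The indicator function of a simple directed cycle $\mathcal C$ is orthogonal to each $\rho_j$. By \eqref{act}, the quantity $(\sum_{\se\in\mathcal C}I_\se)^{1/2}$ therefore changes by at most $J^{-3}$ on $[0,J]$. Its initial value is given by \eqref{data} up to $J^{-4}$. The cycle formed by all the rungs gives the first claim. Each pump lies on a cycle whose other edges are rungs, which gives the second.
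\end{proof}

Next we show that $b$ nearly solves a discrete linear Schr\"odinger equation.

\begin{lemm}\label{chain}
There are a constant $\gamma\geq1$ comparable to $J^{p-2}$ and a real function $\varpi(\tau)$ such that $h_{\rho_j}(I)=\gamma+O(\gamma/J)$ and
\begin{equation}\label{lin}
\dot b_j=\ii\varpi b_j+\ii\gamma\big(A_jb_{j-1}+\overline{A_{j+1}}\,b_{j+1}\big)+r_j,\qquad\|r\|_{\ell^2}\lesssim\frac{\gamma\beta}J,\qquad|\dot A_j|\lesssim\frac\gamma J .
\end{equation}
\end{lemm}

\begin{proof}
Let $I^0$ equal $1$ on the pumps and $0$ on the rungs. By \eqref{H}, the number $\gamma=h_{\rho_j}(I^0)$ is independent of $j$, at least $1$, and comparable to $J^{p-2}$. Lemma \ref{frozen} gives $\|I-I^0\|_{\ell^1}\lesssim1$. So \eqref{hb} gives $h_{\rho_j}(I)=\gamma+O(J^{p-3})$. We now go through the terms of \eqref{H}.

The term $\ell=0$ contributes $\ii\varpi_\se y_\se$ to $\dot y_\se$, where $\varpi_\se=\partial h_0/\partial I_\se$. The polynomial $h_0$ is symmetric, so $\varpi_{\se'}$ is obtained from $\varpi_\se$ by interchanging $I_\se$ and $I_{\se'}$. By \eqref{hb} and the mean value theorem,
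\[
|\varpi_\se-\varpi_{\se'}|\lesssim J^{p-1}|I_\se-I_{\se'}| .
\]
If $\se,\se'$ are both pumps or both rungs, this is $O(J^{p-1}\beta^2)=O(J^{p-3})$. Taking $\varpi=\varpi_{\sr_0}$, we obtain the first term of \eqref{lin} with an acceptable error. In $\dot A_j$ the four frequencies occur with signs $+,+,-,-$, so their contribution is $O(J^{p-3})$.

The terms $\ell=\pm\rho_j$ add up to $2\sum_jh_{\rho_j}(I)\operatorname{Re}(A_jb_{j-1}\overline{b_j})$. Differentiating the monomials in $\bar b$ gives the second term of \eqref{lin}, up to $O(J^{p-3}\beta)$ in $\ell^2$. Differentiating the coefficients in $\bar b$ gives $O(J^{p-3}\beta^3)$ in $\ell^2$. The derivative in any pump variable is $O(J^{p-2}\beta^2)$.

Each monomial $y^{[\ell]}$ with $\ell\in\cL'$ has at least two rung factors, by Proposition \ref{count}. By \eqref{hb} and \eqref{sumL}, these terms contribute $O(J^{p-3}\beta)$ to $\dot b$ in $\ell^2$, and $O(J^{p-3}\beta^2)$ to the derivative of each pump variable. Finally, $\|\mathcal E\|_{\ell^2}\leq J^{p-3}\beta$.
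\end{proof}

The errors in \eqref{lin} are small enough for the current to keep its sign while the signal crosses a fixed fraction of the ladder.

\begin{lemm}\label{ballistic}
There is $c_1\in(0,1)$ such that, for $0\leq\tau\leq\tau_N:=c_1J/\gamma$,
\[
\sum_jj\,|b_j(\tau)|^2\geq\tfrac12\gamma\tau\beta^2 .
\]
\end{lemm}

\begin{proof}
Define
\[
F_j=\operatorname{Im}\big(\overline{A_j}\,\overline{b_{j-1}}\,b_j\big),\qquad D_j=\operatorname{Re}\big(\overline{A_j}\,\overline{A_{j+1}}\,\overline{b_{j-1}}\,b_{j+1}\big),
\]
so that $D_0=D_J=0$. By \eqref{lin} and $|A_j|^2=1+O(\beta^2)$, we have for $1\leq j\leq J$
\[
\dot F_j=\gamma\big(|b_{j-1}|^2-|b_j|^2+D_j-D_{j-1}\big)+r_j',\qquad\sum_j|r_j'|\lesssim\gamma\beta^2/J .
\]
Let $\phi_j=1-j/J$ and $Y=\sum_{j=1}^J\phi_jF_j$. Since $\phi_J=0$, summation by parts gives
\[
\dot Y=\gamma\phi_1|b_0|^2+\frac\gamma J\sum_{j=1}^{J-1}\big(D_j-|b_j|^2\big)+O(\gamma\beta^2/J)\geq-C\gamma\beta^2/J .
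\]
By \eqref{data}, $Y(0)=\beta^2(1+O(1/J))$. Hence $Y\geq\beta^2/2$ on $[0,\tau_N]$ if $c_1$ is small.

Now use \eqref{act} with $\varphi=0$ on the pumps and $\varphi_{\sr_j}=\phi_1+\dots+\phi_j\in[0,j]$. Then $\varphi\cdot\rho_j=-\phi_j$, and so $\varphi\cdot\ell=O(1)$ for $\ell\in\cL'$. Let $X=\sum\varphi_\se I_\se$. By Proposition \ref{count} and Lemma \ref{chain},
\[
\dot X=2\sum_j\phi_jh_{\rho_j}(I)F_j+O(J^{p-3}\beta^2)+O(J^{-3}\beta)=2\gamma Y+O(\gamma\beta^2/J)\geq\tfrac12\gamma\beta^2 .
\]
Since $X(0)\geq0$ and $X\leq\sum j|b_j|^2$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{core}]
Let $\tau_N/2\leq\tau\leq\tau_N$. Then $\sum j|b_j|^2\geq c_1J\beta^2/4$. By Lemma \ref{frozen}, the indices $j<c_1J/24$ contribute at most $c_1J\beta^2/8$ to this sum. Therefore
\[
\sum_{j\geq c_1J/24}|b_j|^2\geq\frac{c_1}8\beta^2=\frac{c_1}8N^{-4}.
\]
By Lemma \ref{set}(i), these rungs have labels at least $c_1NR/(12C_0)$. Since $\|y-a\|_{\ell^2}\leq N^{-8}$, we obtain \eqref{high}. The bounds on $R$ and $\tau_N$ hold for large $K$.
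\end{proof}

\subsection{Growth of Sobolev Norms}\label{sfinite}

We transfer Proposition \ref{core} to the quasi-periodic setting by scaling. Let $\omega\in\bR^\nu$, $n\in\bZ^\nu$ and $\kappa=n\cdot\omega\neq0$. Let $\alpha>0$ satisfy
\begin{equation}\label{alpha}
\alpha^{2p}\leq\kappa^2N^{-K},
\end{equation}
and let $w$ be the solution in Proposition \ref{core} with $\epsilon=\alpha^{2p}/\kappa^2$. Then $\alpha w(\kappa^2t,n\cdot\theta)$ is a global solution of \eqref{hull} with initial data $\alpha G_N(n\cdot\theta)$. Its Fourier coefficients satisfy
\begin{equation}\label{scaled}
\sum_{|k|\geq c_0NR}|c(t,kn)|^2\geq c_0\alpha^2N^{-4}\qquad\text{for }T/2\leq t\leq T:=\tau_N\alpha^{-2p}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{main1}]
Constants may now also depend on $s$, $\mathtt r$ and $\omega$. Put $s_0=2K+10$ and $\vartheta=1-1/(4K+2)$. In the first three items we take $V(x)=\alpha G_N(\kappa x)$. In the first two we take $n=(L,0,\dots,0)$ with $L=N^K$. Then \eqref{alpha} holds for all $\alpha\leq1$ once $N$ is large.

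(1) By \eqref{G} and \eqref{scaled},
\[
\|V\|_s\lesssim\alpha N(LR)^s,\qquad\|u(T)\|_s\gtrsim\alpha N^{s-2}(LR)^s .
\]
For $\alpha=(LR)^{-s}N^{-(s-1)/2}$ the right sides are $N^{-(s-3)/2}$ and $N^{(s-3)/2}$, and $T\leq N^C$. Take $N$ comparable to a large multiple of $\delta^{-2/(s-3)}$.

(2) Take $\alpha=N^{-1}(2LR)^{-\mathtt r}$. Then $|c(n')|\leq N^{-1}(1+|n'|)^{-\mathtt r}$ for all $n'$. Let $M$ be the supremum in the statement. By \eqref{scaled}, $\alpha^2N^{-4}\lesssim M^2(NLR)^{1-2\vartheta\mathtt r}$. Since $LR\leq N^{2K}$,
\[
M\gtrsim N^{\vartheta\mathtt r-7/2}(LR)^{-(1-\vartheta)\mathtt r-1/2}\geq N^{\mathtt r/2-K-4}\geq N .
\]

(3) For $\nu\geq2$ the numbers $\langle n\rangle$ are dense in $\bR$. Choose $n$ with $1/(2R)<\kappa<1/R$, and let $\alpha=N^{-K}$. Then \eqref{alpha} holds and $V$ has frequencies in $[-1,1]$. Its coefficients have sum of moduli at most $5N^{2-K}$, and $\|u(T)\|_s\gtrsim N^{s-K-2}$.

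(4) Take $V(x)=G_N(\omega_1x)$ and $T=\tau_N$. Then $u(t,x)=w(\omega_1^2t,\omega_1x)$, where $w$ solves \eqref{per} with parameter $\epsilon/\omega_1^2$. For $\epsilon\leq\omega_1^2N^{-K}$, \eqref{G} and \eqref{high} give $\|u(T/\epsilon)\|_s\gtrsim N^{s-3}\|V\|_s$.

In (2)--(4) it remains to take $N$ large.
\end{proof}

\subsection{Asymptotic Dynamics}\label{sinfinite}

In this subsection we prove Theorem \ref{main2}, so $\lambda=-1$ and $\nu\geq2$. For each $j$ we place a cascade that is active during $[2^{j-1},2^j]$ on a subset of $\bT^\nu$ of measure $2^{-j}$. Since all bounds in Proposition \ref{core} are polynomial, the gain in high Sobolev norms outweighs the small measure and the small amplitude.

\medskip
{\bf Step 1: The building blocks.} Put
\[
K_1=10pK,\qquad N_j=\lfloor2^{j/K_1}\rfloor,\qquad\alpha_j^{2p}=2^{-j}\tau_{N_j},
\]
and let $R_j$ be the value of $R$ for $N_j$. For large $j$ we have $2^{-2j}\leq\alpha_j^{2p}\leq N_j^{2-K_1}$. In particular, $\alpha_j\leq N_j^{-3}$ and $\alpha_j^2N_j^{-4}\geq4^{-j}$. We abbreviate
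\[
\mathcal D^k(t;\omega,V)=\partial_\omega^kS^\omega(t)V .
\]

Suppose that $\omega^j\in\bR^\nu$ and $n^j\in\bZ^\nu$ satisfy
\begin{equation}\label{window}
1/(2R_j)<n^j\cdot\omega^j<1/R_j,
\end{equation}
and let $\Gamma_j(\theta)=\alpha_jG_{N_j}(n^j\cdot\theta)$. Then \eqref{alpha} holds, and \eqref{scaled} gives
\begin{equation}\label{blocklow}
\|\mathcal D^k(t;\omega^j,\Gamma_j)\|_{L^2}^2\geq c_04^{-j}(c_0N_j/2)^{2k},\qquad2^{j-1}\leq t\leq2^j .
\end{equation}

Consider the Banach algebra with norm $\sum_n(1+|n\cdot\omega^j|)^k|\widehat V(n)|$. The linear flow is an isometry of this algebra, and $\Gamma_j$ has norm at most $5\cdot2^k/N_j$. By the contraction principle, for fixed $k$ and $T$,
\begin{equation}\label{blocksmall}
M_j'(k,T):=\sup_{0\leq\mu\leq1,\ |t|\leq T}\|\mathcal D^k(t;\omega^j,\mu\Gamma_j)\|_{L^\infty}\longrightarrow0\qquad(j\to\infty).
\end{equation}
Also $M_j'(k,0)\leq5/N_j$ for all $k$.

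Fix $\chi_j,\psi_j\in C^\infty(\bT;[0,1])$ with $\chi_j\psi_j=0$, such that $\{\psi_j=1\}$ has measure $2^{-j}$ and $\{\chi_j=1\}$ has measure $1-2^{1-j}$.

\medskip
{\bf Step 2: The induction.} We use the Banach--Mazur theorem \cite[Theorem 8.33]{Ke}. Two players alternately choose a decreasing sequence of nonempty open subsets of $\bR^\nu$. If the second player can force the intersection to lie in a given set, then that set is residual.

Fix a large $j_0$ and put $V_{j_0-1}=0$. In round $j\geq j_0$, the first player has chosen an open set $O_j'$, and $V_{j-1}\in C^\infty(\bT^\nu)$ is known. We make three choices.

First, choose $\omega^j\in O_j'\cap\bQ^\nu$ and $n^j$ satisfying \eqref{window}. This is possible because the vectors that satisfy \eqref{window} for some $n^j$ form an open set containing all non-resonant vectors. By Lemma \ref{local}(ii), the flow $S^{\omega^j}$ is global.

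Second, choose $m^j\in\bZ^\nu\setminus\{0\}$ with $m^j\cdot\omega^j=0$, and put
\[
V_j(\theta)=\chi_j(m^j\cdot\theta)V_{j-1}(\theta)+\psi_j(m^j\cdot\theta)\Gamma_j(\theta),\qquad\Theta_j=\{\theta:\chi_j(m^j\cdot\theta)=1\}.
\]
If $m^j$ is replaced by larger and larger multiples, the indicator of $\Theta_j$ tends weak-$*$ to $1-2^{1-j}$. This convergence is uniform against compact subsets of $L^1$. So we may arrange that, for $k\leq j$ and $|t|\leq2^j$,
\begin{equation}\label{keep}
\|\mathcal D^k(t;\omega^j,V_{j-1})\|_{L^2(\Theta_j)}\geq(1-2^{1-j})\|\mathcal D^k(t;\omega^j,V_{j-1})\|_{L^2}-2^{-j}.
\end{equation}

Third, using Lemma \ref{local}(i), choose an open set $O_j\subset O_j'$ containing $\omega^j$, of diameter at most $2^{-j}$, such that
\begin{equation}\label{close}
\|\mathcal D^k(t;\omega,\mu V_j)-\mathcal D^k(t;\omega^j,\mu V_j)\|_{L^\infty}\leq2^{-j}
\end{equation}
for $\omega\in O_j$, $0\leq\mu\leq1$, $k\leq j$ and $|t|\leq2^j$. The set $O_j$ is the move of the second player.

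The two cutoffs are constant on each closed line $\theta+\bR\omega^j$. On such a line, \eqref{hull} is a periodic NLS. Uniqueness for that equation gives
\begin{equation}\label{leaf}
\mathcal D^k(t;\omega^j,\mu V_j)(\theta)=
\begin{cases}
\mathcal D^k(t;\omega^j,\mu'V_{j-1})(\theta),&\psi_j(m^j\cdot\theta)=0,\\
\mathcal D^k(t;\omega^j,\mu''\Gamma_j)(\theta),&\psi_j(m^j\cdot\theta)\neq0,
\end{cases}
\end{equation}
where $\mu'=\mu\chi_j(m^j\cdot\theta)$ and $\mu''=\mu\psi_j(m^j\cdot\theta)$ are treated as constants.

\medskip
{\bf Step 3: Convergence.} Let $\omega\in\bigcap O_j$, so that $\omega^j\to\omega$. Fix $k$ and $T$, and put
\[
M_j=\sup_{0\leq\mu\leq1,\ |t|\leq T}\|\mathcal D^k(t;\omega^j,\mu V_j)\|_{L^\infty}<\infty,\qquad U_j^k(t)=\mathcal D^k(t;\omega^j,V_j).
\]
Suppose that $j>j_0$, $j-1\geq k$ and $2^{j-1}\geq T$. Since $\omega^j\in O_{j-1}$, \eqref{close} and \eqref{leaf} give
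\begin{equation}\label{step}
M_j\leq\max\{M_{j-1}+2^{1-j},\,M_j'(k,T)\},\qquad|U_j^k-U_{j-1}^k|\leq2^{1-j}\ \text{ on }[-T,T]\times\Theta_j .
\end{equation}
By \eqref{blocksmall}, the sequence $M_j$ is bounded. By the Borel--Cantelli lemma, almost every $\theta$ lies in $\Theta_j$ for all large $j$. Hence $U_j^k$ converges to a limit $U^k$, locally uniformly in $t$ for almost every $\theta$, and also in $C([-T,T];L^2)$. The limit is bounded on $[-T,T]\times\bT^\nu$.

Put $U=U^0$. Passing to the limit in distributions, we find that $U^k=\partial_\omega^kU$ and that $U$ solves \eqref{hull}. Taking $T=0$ in \eqref{step}, we also get
\begin{equation}\label{small}
\|\partial_\omega^kU(0)\|_{L^\infty}\leq5/N_{j_0}+2^{1-j_0},\qquad k\leq j_0 .
\end{equation}

\medskip
{\bf Step 4: The lower bound.} Let $j\geq\max(k,j_0)$ and $2^{j-1}\leq t\leq2^j$. The vectors $m^j$ and $n^j$ are linearly independent, so $(m^j\cdot\theta,n^j\cdot\theta)$ is uniformly distributed on $\bT^2$. Restricting to $\{\psi_j(m^j\cdot\theta)=1\}$ and using \eqref{leaf} and \eqref{blocklow}, we obtain
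\[
\|U_j^k(t)\|_{L^2}^2\geq c_08^{-j}(c_0N_j/2)^{2k}.
\]
For $i>j$, \eqref{keep}, \eqref{close} and \eqref{leaf} give
\[
\|U_i^k(t)\|_{L^2}\geq(1-2^{1-i})\|U_{i-1}^k(t)\|_{L^2}-3\cdot2^{-i}.
\]
Iterating this inequality, we conclude that
\[
\|\partial_\omega^kU(t)\|_{L^2}\geq\tfrac12\|U_j^k(t)\|_{L^2}-1\geq C_k^{-1}t^{k/K_1-3/2}-1 .
\]
Consequently, for every $k\geq4K_1$,
\begin{equation}\label{growth}
\|\partial_\omega^kU(t)\|_{L^2}\geq t^{k/(2K_1)}\qquad\text{for all sufficiently large }t .
\end{equation}

By the Banach--Mazur theorem, a solution $U$ with the properties obtained in Steps 3 and 4 exists for a residual set of $\omega$. Intersect these sets over all large $j_0$, and remove the countably many hyperplanes of resonant vectors. This is the residual set in the theorem.

\medskip
{\bf Step 5: The solution on the line.} Given $\omega$ in this set and $\delta>0$, choose $j_0\geq1/\delta$ so that the right side of \eqref{small} is at most $\delta$. By Fubini's theorem, for almost every $\theta$ the function
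\[
u(t,x)=U(t,\theta+x\omega)
\]
solves \eqref{nls} in distributions, and $\partial_x^ku=U^k(t,\theta+x\omega)$ is bounded on every strip. By the equation, $u$ has a smooth representative with all derivatives bounded on strips. This gives (1) and, with Lemma \ref{local}(iii), also (2).

The flow $\theta\mapsto\theta+x\omega$ is ergodic. Apply Birkhoff's theorem to the countably many functions $|\partial_\omega^kU(t)-\Pi|^2$, where $t$ is rational and $\Pi$ is a trigonometric polynomial on $\bT^\nu$ with coefficients in $\bQ+\ii\bQ$. For almost every $\theta$, this shows that $\partial_x^ku(t,\cdot)$ is Besicovitch quasi-periodic and that $c(t,n)=\widehat U(t,n)e^{\ii n\cdot\theta}$. Both facts extend to all real $t$, because $\partial_x^ku$ is locally Lipschitz in $t$, uniformly in $x$. This proves (3).

Finally, $\|u(t)\|_s\geq\|\partial_\omega^kU(t)\|_{L^2}$ for $k=\lfloor s\rfloor$. So \eqref{growth} gives (4) with $s_1=4K_1$ and $\sigma=1/(4K_1)$. This proves Theorem \ref{main2}.\qed

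\subsection{Corollary and Remark}

Since the cascade is one-dimensional, it does not depend on the arithmetic of a higher-dimensional torus.

\begin{coro}
Let $p\geq2$ and $s>3$. On every flat torus, rational or irrational, and for every $0<\delta<1/2$, the equation $\ii\partial_tu+\Delta u\pm|u|^{2p}u=0$ has a smooth global solution with $\|u(0)\|_{H^s}\leq\delta$ and $\|u(T)\|_{H^s}\geq\delta^{-1}$ for some $0<T\leq\delta^{-C}$. Here $C$ depends only on $p$, $s$ and the torus.
\end{coro}

\begin{proof}
Let $e^{\ii\xi\cdot x}$ be a nontrivial character. Apply Theorem \ref{main1}(1) with $\nu=1$ and $\omega=|\xi|$, and regard the solution as a function of $\xi\cdot x/|\xi|$.
\end{proof}

\begin{rema}\label{limits}
(a) The data in Theorem \ref{main1} are supported on a line in $\bZ^\nu$. By continuous dependence on $[0,T]$, the growth in item (1) persists under small smooth perturbations on $\bT^\nu$. So it also occurs for data all of whose Fourier coefficients are nonzero.

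(b) The condition $s>3$ comes from the choice $\beta=1/J$. This choice keeps the signal from shifting the pump frequencies enough to reverse the current. We do not treat $1<s\leq3$, and we have not tried to optimize $s_0$, $s_1$, $\vartheta$ or $\sigma$.

(c) The function $U(0)$ behind Theorem \ref{main2} is bounded and smooth in the direction $\omega$, but the construction does not make it continuous on $\bT^\nu$. Each new cascade is placed on a set from which the earlier ones have been removed. For periodic or Bohr almost periodic data, it would have to run in their presence. Bourgain's original question is therefore not settled here.
\end{rema}

\section{Appendix}

\begin{lemm}[Standard Cauchy theory]\label{local}
Let $\omega\in\bR^\nu$ be arbitrary.
\begin{itemize}
\item[(i)] For $V\in C^\infty(\bT^\nu)$, equation \eqref{hull} has a unique maximal smooth solution $S^\omega(t)V$. Suppose it exists on $[-T,T]$ for all $V$ in a compact set $\mathcal V\subset C^\infty(\bT^\nu)$. Then the same holds for all $\omega'$ near $\omega$, and $S^{\omega'}(t)V\to S^\omega(t)V$ in $C^\infty$ as $\omega'\to\omega$, uniformly for $|t|\leq T$ and $V\in\mathcal V$.
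\item[(ii)] If $\lambda=-1$ and $\omega\in\bQ^\nu$, every smooth solution is global.
\item[(iii)] Two smooth solutions of \eqref{nls} on $[-T,T]\times\bR$ with the same initial data coincide, provided that they and their $x$-derivatives are bounded.
\end{itemize}
\end{lemm}

\begin{proof}
(i) For $k>\nu/2$, the space $H^k(\bT^\nu)$ is an algebra. On it, $e^{\ii t\partial_\omega^2}$ is unitary and strongly continuous in $(t,\omega)$. The contraction principle with parameters gives local existence, uniqueness and continuity in $(\omega,V)$. These extend to compact intervals of existence by iteration. The estimate $\||U|^{2p}U\|_{H^k}\leq C_k\|U\|_{L^\infty}^{2p}\|U\|_{H^k}$ shows that the solution remains smooth as long as it is bounded.

(ii) The functions $x\mapsto U(t,\theta+x\omega)$ solve \eqref{nls} and have a common period. Conservation of their mass and energy bounds them in $H^1$, and hence in $L^\infty$, uniformly in $t$ and $\theta$.

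(iii) Let $d$ be the difference of the two solutions and $\varphi=e^{-|x|/L}$. Then
\[
\Big|\frac d{dt}\int\varphi|d|^2\Big|\leq C\int\varphi|d|^2+L^{-2}\int\varphi|\partial_xd|^2\leq C\int\varphi|d|^2+\frac CL .
\]
Apply Gronwall's inequality and let $L\to\infty$.
\end{proof}

The last lemma is an application of Heath-Brown's square sieve \cite{HB}. We count $0$ as a perfect square.

\begin{lemm}[Square values]\label{sieve}
Let $Q\in\bZ[X_1,\dots,X_d]$ have degree at most two in each variable and coefficients bounded by $B^3$. Suppose that $Q$ is negative at some real point. Let the $X_i$ be independent, each uniformly distributed on $B$ consecutive integers in $[-B^2,B^2]$. Then $Q(X)$ is a perfect square with probability $O_d(B^{-1/4})$.
\end{lemm}

\begin{proof}
We may assume that $B$ is large. A nonzero polynomial of bounded degree vanishes at $X$ with probability $O(1/B)$. So it suffices to consider nonzero squares. We use induction on $d$. The case $d=0$ is trivial. Write $Q=aX_d^2+bX_d+c$ and $D=b^2-4ac$, where $a,b,c$ are polynomials in the other variables.

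Suppose first that $D\equiv0$. If $a\equiv0$, then $Q=c$ and the induction hypothesis applies. Otherwise we use $4aQ=(2aX_d+b)^2$. Since $Q<0$ on an open set, $a$ is negative somewhere. Whenever $Q(X)$ is a nonzero square, $a$ is a square. So the induction hypothesis for $a$ gives the claim.

Now suppose that $D\not\equiv0$. Up to probability $O(1/B)$, we may fix $X_1,\dots,X_{d-1}$ with $D\neq0$. Let $\mathcal P$ be the set of primes in $[B^{1/3},2B^{1/3}]$ that do not divide $D$. A nonzero integer of size $B^{O_d(1)}$ has $O_d(1)$ prime factors in this interval. Thus $\#\mathcal P\gtrsim B^{1/3}/\log B$. Using Legendre symbols, put
\[
Z=\frac1{\#\mathcal P}\sum_{q\in\mathcal P}\Big(\frac{Q(X)}q\Big).
\]
If $Q(X)$ is a nonzero square, then $Z\geq1/2$.

For $q\in\mathcal P$, the sum of $\big(\frac{Q(X)}q\big)$ over $X_d$ modulo $q$ equals $-\big(\frac aq\big)$, so it has modulus at most one. By the Chinese remainder theorem, for distinct $q,q'\in\mathcal P$,
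\[
\Big|\mathbb E\,\Big(\frac{Q(X)}q\Big)\Big(\frac{Q(X)}{q'}\Big)\Big|\leq\frac1{qq'}+\frac{qq'}B\lesssim B^{-1/3}.
\]
Hence $\mathbb EZ^2\leq1/\#\mathcal P+O(B^{-1/3})\lesssim B^{-1/4}$, and Chebyshev's inequality finishes the proof.
\end{proof}

\end{document}
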